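\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\title{Words have width at most three in $\SL(n,\Z)$ for large $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

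\begin{abstract}
We prove that, if $w$ is a non-trivial word and $n$ is large enough, then every element of $\SL_n(\Z)$ is a product of three values of $w$. The previous bound, due to Avni and Meiri, was 87, and three cannot be replaced by two. The result holds uniformly over all rings of $S$-integers in global fields. We also show that two values suffice for matrices that are far from scalar modulo every prime, and that, for large $n$, every element of $\SL_n(\Z)$ is a product of two commutators.
\end{abstract}

\maketitle

\section{Introduction}

Let $w$ be a word, that is, an element of a free group $F_d$. For a group $\Gamma$, we write
\[
w(\Gamma):=\{w(g_1,\ldots,g_d)\mid g_i\in\Gamma\}
\]
for the set of its values. The width of $w$ in $\Gamma$ is the least $C$ such that every element of $\langle w(\Gamma)\rangle$ is a product of at most $C$ values and inverses of values. Waring's problem for a family of groups asks for the best bound on the width of a fixed word in the large members of the family.

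For finite groups the answer is known. By work of Larsen, Shalev and Tiep \cite{LS,LST1}, two values of a non-trivial word suffice in all large finite simple groups. The same authors showed in \cite{LST2} that three values suffice in all large finite quasisimple groups, and that two may fail because of the center. Three values also suffice in $\SL_n(\Z_p)$ when $p$ is large \cite{AGKS}.

For arithmetic groups the known bounds are much weaker. Dennis and Vaserstein \cite{DV} proved that the commutator word has width at most six in $\SL_n(\Z)$ for large $n$. Avni and Meiri \cite{AM} were the first to treat all words. They proved that every element of $\SL_n(\Z)$ is a product of at most 87 values of $w^{\pm1}$ once $n$ is large in terms of $w\neq1$, and that 80 suffice on a congruence subgroup. They also bounded the width of all words in $\SL_n(\Z)$, $n\geq3$, in terms of $n$ alone. Gvozdevsky \cite{Gv} extended the last result to Chevalley groups over number rings, with a bound depending on the root system and on the degree of the field.

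Our main result solves Waring's problem for the groups $\SL_n(\Z)$. By an \emph{arithmetic ring} we mean the ring of $S$-integers of a global field, for a finite non-empty set of places $S$ containing the archimedean ones.

\begin{theorem}\label{thm:three}
For any non-trivial words $w_1,w_2,w_3$ there is $n_0$ such that, for all $n\geq n_0$,
\[
\SL_n(\Z)=w_1(\SL_n(\Z))\,w_2(\SL_n(\Z))\,w_3(\SL_n(\Z)).
\]
The same holds, with the same $n_0$, when $\Z$ is replaced by any arithmetic ring.
\end{theorem}

The number three is optimal, even on congruence subgroups. Thus both constants of \cite{AM}, 87 and 80, can be replaced by 3 and by nothing smaller. The obstruction is the one found in \cite[\S4]{LST2}.

\begin{proposition}\label{prop:sharp}
Let $n\equiv2\pmod 4$. Every congruence subgroup of $\SL_n(\Z)$ contains an element that is not a product of two eighth powers.
\end{proposition}

These elements are scalar modulo some prime. Far from the scalars, two values are enough. Define the \emph{support} of $g\in\SL_n(R)$ by
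\[
\supp(g):=\min\{\rank_{R/\fp}(g-\lambda I)\mid \fp\text{ a maximal ideal of }R,\ \lambda\in R/\fp\}.
\]

\begin{theorem}\label{thm:two}
For any $\e>0$ and any non-trivial words $w_1,w_2$ there is $n_0$ with the following property. If $n\geq n_0$ and $R$ is an arithmetic ring, then every $g\in\SL_n(R)$ with $\supp(g)\geq\e n$ lies in $w_1(\SL_n(R))\,w_2(\SL_n(R))$.
\end{theorem}

Both theorems come from a statement about a single conjugacy class. We say that a Dedekind domain $R$ has \emph{property $P(c)$} if, for some $3\leq k\leq c$, every element of $\SL_k(R)$ is a product of at most $c$ commutators.

\begin{theorem}\label{thm:class}
Let $c\geq3$, let $\e>0$, and let $\cW$ be a finite set of non-trivial words. For every large enough $n$ there is an element $D\in\SL_n(\Z)$ of finite order such that, for every Dedekind domain $R$ with property $P(c)$, the conjugacy class $\cC$ of $D$ in $\SL_n(R)$ satisfies:
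\begin{enumerate}
\item $\cC=\cC^{-1}$, and $\cC\subseteq w(\SL_n(R))$ for all $w\in\cW$.
\item $\cC^2$ contains every $g\in\SL_n(R)$ with $\supp(g)\geq\e n$.
\item $\cC^3=\SL_n(R)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:comm}
There is $n_0$ such that, for all $n\geq n_0$ and all arithmetic rings $R$, every element of $\SL_n(R)$ is a product of two commutators.
\end{corollary}

\begin{remark}
Applying the conclusion of Theorem \ref{thm:three} to the commutator word gives $P(c)$ for some $c$. Hence that conclusion holds for a Dedekind domain $R$ if and only if $R$ has $P(c)$ for some $c$. It fails for $\mathbb{C}[x]$, by \cite{DV}. Avni and Meiri asked in \cite[Remark 1.5]{AM} whether widths of words are bounded uniformly over rings of $S$-integers. Theorem \ref{thm:three} gives a positive answer when $n$ is large in terms of the word.
\end{remark}

\begin{remark}
We do not know whether the bound $\e n$ in Theorem \ref{thm:two} can be lowered to 1, or whether one commutator suffices in Corollary \ref{cor:comm}. We have not tried to optimize $n_0$.
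\end{remark}

For completeness, we also determine the order of growth of the other constant of \cite{AM}. Here the methods are known, and we only keep track of the dependence on $n$.

\begin{theorem}\label{thm:fix.n}
There is a constant $C_0$ such that, for every $n\geq3$, the largest width of a word in $\SL_n(\Z)$ lies between $n$ and $164n+C_0$.
\end{theorem}

We now outline the proof of Theorem \ref{thm:class}. An \emph{$s$-frame} in a free $R$-module $V$ is a split injection $v\colon R^s\to V$, which we also regard as an $s$-tuple of vectors. An endomorphism $g$ \emph{displaces} $v$ if the concatenation $(v,gv)$ is a frame, and it \emph{displaces $v$ twice} if $(v,gv,g^2v)$ is a frame. We write $T^{\oplus M}$ for the block diagonal matrix with $M$ blocks equal to $T$. The heart of the paper is the following statement, in which no words appear.

\begin{theorem}\label{thm:step}
Let $c\geq3$ and $0<\e\leq 1/5$. There is a square-free integer $N$ with the following property. For every $M\geq1$ and every $n$ that is large in terms of $c,\e,M$, there is $D=T^{\oplus M}\oplus I_k\in\SL_n(\Z)$, with $T^N=I$ and $k\geq1$, such that:
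\begin{enumerate}
\item $D$ is conjugate to $D^{-1}$ in $\GL_n(\Z)$, and it displaces an $\lfloor n/4\rfloor$-frame.
\item If $R$ is a Dedekind domain with property $P(c)$ and $g\in\SL_n(R)$ displaces an $s$-frame with $s\geq\e n$, then $g$ is a product of two $\GL_n(R)$-conjugates of $D$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:step} is proved in \S\ref{sec:step} by block Gaussian elimination. Over a field, this is the method of Sourour \cite{So} and of Ellers and Gordeev \cite{EG}, with distinct eigenvalues in the role played here by comaximal cyclotomic polynomials. Over $\Z$, the elimination stops at a block over which we have no control. The main new idea is to create, early on, a large invariant summand on which the matrix is a prescribed permutation, and to carry it through the remaining steps. At the end this summand absorbs the uncontrolled block, by a variant of the device of \cite{DV} that spreads a long product over many diagonal blocks. In \S\ref{sec:class} we show that $D$ is a word value, and that one more conjugate of $D$ makes any matrix displace a large frame. The remaining results are proved in \S\ref{sec:words} and \S\ref{sec:fix.n}.

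\section{Proof of Theorem \ref{thm:step}}\label{sec:step}

Throughout this section, $R$ is a Dedekind domain and $V$ is a free $R$-module of finite rank. Conjugacy means conjugacy in the general linear group, $[a,b]=aba^{-1}b^{-1}$, and $e_{i,j}(a)$ is an elementary matrix. For a frame $v$, we write $V/v$ for the quotient of $V$ by the image of $v$, and $x\mapsto\bar x$ for the quotient map.

\begin{lemma}\label{lem:frames}\leavevmode
\begin{enumerate}
\item If $x$ is a frame, and $y\colon R^b\to V$ and $\varphi\colon V\to R^b$ satisfy $\varphi x=0$ and $\varphi y=I$, then $(x,y)$ is a frame.
\item Every frame $x$ extends to a basis. In particular, $V/x$ is free, a linear map on $V$ can be prescribed arbitrarily on $x$, and $\GL(V)$ is transitive on $s$-frames.
\item Suppose $\rank V\geq a+b+1$. Then any $a$ vectors of $V$ are killed by some surjection $V\to R^b$. Dually, any $a$ linear functionals vanish on some $b$-frame.
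\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $\psi$ be a left inverse of $x$. Then $\binom{\psi}{\varphi}(x,y)$ is block unitriangular. By Steinitz's theorem, stably free $R$-modules are free, and a projective module of rank at least $b+1$ has a free direct summand of rank $b$. The first fact gives (2). For (3), the annihilator of the vectors in $V^*$ is a direct summand, since the quotient is torsion-free. Its rank is at least $b+1$, so the second fact applies.
\end{proof}

\begin{definition}
Let $g\in\GL(V)$, and let $v\colon R^b\to V$ and $\pi\colon V\to R^b$ satisfy $\pi v=\pi gv=I$. The map
\[
g'\colon V/v\to V/v,\qquad g'\bar x=\overline{gx-gv\pi gx},
\]
is called a \emph{reduction of $g$ of step $b$}.
\end{definition}

With respect to $V=v(R^b)\oplus\ker\pi$, we have $g=\left(\begin{smallmatrix}I&\beta\\ \gamma&\alpha\end{smallmatrix}\right)$. After identifying $\ker\pi$ with $V/v$, the reduction is the Schur complement $g'=\alpha-\gamma\beta$. In particular, $\det g'=\det g$. We will use the following consequence of Lemma \ref{lem:frames}(2).
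\begin{equation}\label{eq:free}
\parbox{0.85\textwidth}{If $(v,gv,gz)$ is a frame and $A$ is any matrix of the appropriate size, then $g$ has a reduction $g'$ on $V/v$ with $g'\bar z=\overline{gz+gvA}$.}
\end{equation}
Indeed, choose $\pi$ with $\pi v=\pi gv=I$ and $\pi gz=-A$.

Factorizations can be lifted from a reduction:

\begin{lemma}\label{lem:lift}
Let $g'$ be a reduction of $g$ of step $b$, and suppose that $g'$ is a product of two conjugates of a matrix $D'$. Let $E\in\GL_b(R)$ be conjugate to $E^{-1}$. Assume that $f(E)=0$ and $f'(D')=0$ for some polynomials $f,f'$ that generate the unit ideal of $\Z[x]$. Then $g$ is a product of two conjugates of $E\oplus D'$.
\end{lemma}

\begin{proof}
Write $g'=Y_1Y_2$ with $Y_i$ conjugate to $D'$. In the notation above,
\[
g=\begin{pmatrix}E&0\\ \gamma E&Y_1\end{pmatrix}\begin{pmatrix}E^{-1}&E^{-1}\beta\\0&Y_2\end{pmatrix}.
\]
Each factor makes $V$ an $R[x]$-module which is an extension of two modules, one killed by $f$ and the other by $f'$. Such an extension splits. Hence the factors are conjugate to $E\oplus Y_1$ and $E^{-1}\oplus Y_2$.
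\end{proof}

The next lemma provides the three kinds of reduction that we need.

\begin{lemma}\label{lem:moves}
Let $g\in\GL(V)$.
\begin{enumerate}
\item If $g$ displaces a $b$-frame and $\rank V\geq4b+1$, then some reduction of $g$ of step $b$ displaces a $b$-frame.
\item If $g$ displaces a $(6t+1)$-frame, then some reduction of $g$ of step $t$ displaces a $t$-frame twice.
\item Suppose that $g$ displaces an $(a+b)$-frame twice, and let $J\in\GL_a(R)$. Then there are a reduction $g'$ of step $a$ and a $g'$-invariant free direct summand $W$ of rank $a$ such that $g'|_W$ has matrix $J$ in some basis, and the map induced by $g'$ modulo $W$ displaces a $b$-frame.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v$ be a $b$-frame displaced by $g$. By Lemma \ref{lem:frames}(3), there is a surjection $\varphi\colon V\to R^b$ that kills $g^{-1}v$, $v$ and $gv$. Choose $z$ with $\varphi z=I$. Then $(v,gv,z)$ and $(g^{-1}v,v,z)$ are frames, and hence so is $(v,gv,gz)$. Choose $\theta\colon V\to R^b$ with $\theta v=\theta z=0$ and $\theta gv=I$, and put
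\[
u=gz+gv(I-\theta gz).
\]
By \eqref{eq:free}, there is a reduction $g'$ on $V/v$ with $g'\bar z=\bar u$. Since $\theta u=I$, the tuple $(v,z,u)$ is a frame. Thus $g'$ displaces $\bar z$.

(2) Write the displaced frame as $(z,y)$, where $z$ is a $t$-frame and $y$ is a $(5t+1)$-frame. The tuple $(gz,g^2z)$ is a frame; let $\psi\colon V\to R^{2t}$ be a left inverse. The coordinates of $\psi y$ and $\psi gy$ are $4t$ functionals on $R^{5t+1}$, so they vanish on a $t$-frame $B$ in $R^{5t+1}$. Put $v=yB$. Then $(v,gv,z,gz)$ is a frame. Since $\psi$ kills $v$ and $gv$, the tuple $(v,gv,gz,g^2z)$ is also a frame. Choose $\theta\colon V\to R^t$ with $\theta v=\theta z=\theta gz=0$ and $\theta gv=I$, and put
\[
u=g^2z+gv(I-\theta g^2z).
\]
Applying \eqref{eq:free} to the tuple $(z,gz)$, we get a reduction $g'$ on $V/v$ with $g'\bar z=\overline{gz}$ and $g'\overline{gz}=\bar u$. Since $\theta u=I$, the tuple $(v,z,gz,u)$ is a frame. Thus $g'$ displaces $\bar z$ twice.

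(3) Write the frame as $(y,z)$, where $y$ is an $a$-frame and $z$ is a $b$-frame. Put $v=gy-yJ$. As $J$ is invertible, $(v,gv,gy)$ is obtained from $(y,gy,g^2y)$ by an invertible change of basis. Hence $(v,gv,gy,gz)$ is a frame. By \eqref{eq:free} with $A=0$, there is a reduction $g'$ on $V/v$ with
\[
g'\bar y=\overline{gy}=\bar yJ,\qquad g'\bar z=\overline{gz}.
\]
The tuple $(v,y)$ is a frame with the same image as $(y,gy)$, so $\bar y$ is a frame. Let $W$ be its image. Then $(V/v)/W=V/(y,gy)$, and the image of $(z,gz)$ in this module is a frame.
\end{proof}

An invariant summand survives reductions performed in the quotient:

\begin{lemma}\label{lem:carry}
Let $W\subseteq V$ be a $g$-invariant free direct summand, let $h$ be the map induced by $g$ on $V/W$, and let $h'$ be a reduction of $h$. Then $g$ has a reduction $g'$ of the same step, with an invariant direct summand $W'$, such that $g'|_{W'}$ is isomorphic to $g|_W$ and $g'$ induces $h'$ modulo $W'$.
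\end{lemma}

\begin{proof}
Let $(v_0,\pi_0)$ define $h'$. Lift $v_0$ to $v\colon R^b\to V$, and let $\pi$ be the pull-back of $\pi_0$ to $V$. Then $\pi v=\pi gv=I$, and $W$ is a direct summand of $\ker\pi$. Let $W'$ be the image of $W$ in $V/v$. For $x\in W$ we have $\pi gx=0$, so $g'\bar x=\overline{gx}$. The assertion about $h'$ is immediate from the definition of a reduction.
\end{proof}

We turn to the block that remains at the end of the elimination. The following lemma is essentially contained in \cite{DV}.

\begin{lemma}\label{lem:comm}
If $R$ has property $P(c)$ and $K\geq c$, then every element of $\SL_K(R)$ is a product of $c+20$ commutators.
\end{lemma}

\begin{proof}
Let $k$ be as in $P(c)$. Let $U$ and $L$ be the upper and lower unitriangular subgroups of $\SL_K(R)$, and let $S=I_{K-k}\oplus\SL_k(R)$. We claim that $\SL_K(R)=LULSU$ for all $K\geq k$. This is clear for $K=k$. For $K>k$, let $U_1$ and $L_1$ be the groups generated by the matrices $e_{1,j}(a)$ and $e_{j,1}(a)$, respectively. Since $R$ has stable rank at most two, an element of $L_1$ makes the last $K-1$ entries of a unimodular column unimodular. An element of $U_1$ then makes the first entry 1, and an element of $L_1$ clears the others. Hence
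\[
\SL_K(R)=L_1U_1L_1\,(1\oplus\SL_{K-1}(R))\,U_1.
\]
As $1\oplus\SL_{K-1}(R)$ normalizes $U_1$ and $L_1$, the claim follows by induction.

It remains to write $u\in U$ as a product of five commutators. The matrix $e_{i,i+1}(a)$ is a commutator in a copy of $\SL_3(R)$ on three consecutive coordinates. For $i$ in a fixed residue class modulo 4, these triples are disjoint. So $u$ is a product of four commutators and a matrix $u'\in U$ with zero superdiagonal. Let $u_0\in U$ be the Jordan block. The vectors $(u'u_0-I)^{K-i}e_K$, for $1\leq i\leq K$, are the columns of a unitriangular matrix, and this matrix conjugates $u_0$ to $u'u_0$. Thus $u'=(u'u_0)u_0^{-1}$ is a commutator.
\end{proof}

Fix a prime $m\geq3(c+20)+2$, and let $P\in\SL_m(\Z)$ be the permutation matrix of the cycle $\sigma=(1\,2\,\ldots\,m)$. For $\rho\in S_m$, let $P_\rho^{(K)}$ be the automorphism of $(R^K)^m$ that maps the $i$th summand identically onto the $\rho(i)$th.

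\begin{lemma}\label{lem:wreath}
There is an even permutation $\tau\in S_m$ with $\tau(1)=1$ such that the following holds. If $R$ has property $P(c)$, $K\geq c$ and $h\in\SL_K(R)$, then $\diag(h,I,\ldots,I)P_\tau^{(K)}$ is a product of two conjugates of $P^{\oplus K}$.
\end{lemma}

\begin{proof}
Let $c'=c+20$, and let $\eta$ be the product of the transpositions $(3j-1\ \ 3j)$ for $1\leq j\leq c'$. Let $\rho$ be the cycle $(\eta(1)\ \ldots\ \eta(m))$, and put $\tau=\sigma\rho^{-1}$. Since $\eta$ fixes $1$ and $m$, we have $\rho(m)=1=\sigma(m)$, so $\tau(1)=1$.

By Lemma \ref{lem:comm}, $h=[a_{c'},b_{c'}]\cdots[a_1,b_1]$. Put
\[
x_{3j-1}=a_j^{-1},\qquad x_{3j}=b_j^{-1},\qquad x_{3j+1}=a_jb_j\qquad(1\leq j\leq c'),
\]
and let all the other $x_i$, including $x_1$ and $x_m$, be $I$. Then $x_m\cdots x_1=I$ and $x_{\eta(m)}\cdots x_{\eta(1)}=h$. Define
\[
X=P_\sigma^{(K)}\diag(x_1,\ldots,x_{m-1},I),\qquad Y=P_\rho^{(K)}\diag(x_1,\ldots,x_{m-1},h^{-1}).
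\]
Each of $X$ and $Y$ permutes the $m$ summands cyclically, and its $m$th power is the identity on the first summand. So both are conjugate to $P^{\oplus K}$, and so is $Y^{-1}$. Finally,
\[
XY^{-1}=P_\sigma^{(K)}\diag(I,\ldots,I,h)\big(P_\rho^{(K)}\big)^{-1}=\diag(h,I,\ldots,I)P_\tau^{(K)}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:end}
Assume that $R$ has property $P(c)$. Let $b\geq c$, and put $K_0=5mb$, $K_1=6m^2b$ and $K=K_0+K_1$. Suppose that $h\in\SL(V)$ has an invariant direct summand $W\cong(R^K)^m$ on which it acts as $P_\tau^{(K)}$, and that $r=\rank V/W\leq4b$. Then $h$ is a product of two conjugates of $P^{\oplus K_1}\oplus I_k$, where $k=mK_0+r$.
\end{lemma}

\begin{proof}
Write $V=(R^K)^m\oplus V_0$ with $V_0$ free of rank $r$. The images under $h$ of a basis of $V_0$ have altogether $mr\leq4mb$ components in $R^K$. By Lemma \ref{lem:frames}(3), there is a decomposition $R^K=F_0\oplus F_1$ into free modules of ranks $K_0$ and $K_1$ such that all these components lie in $F_0$. Both summands of
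\[
V=F_1^m\oplus(F_0^m\oplus V_0)
\]
are then $h$-invariant. Therefore $h$ is conjugate to $P_\tau^{(K_1)}\oplus h_1$, where $h_1\in\GL_k(R)$. As $\tau$ is even, $\det h_1=1$.

We have $k\leq5m^2b+4b\leq K_1$, and $P_\tau^{(K_1)}$ is the identity on the first copy of $R^{K_1}$. Exchanging $k$ coordinates of this copy with the coordinates of $h_1$, we see that $h$ is conjugate to
\[
\Big(\diag(h_1\oplus I_{K_1-k},I,\ldots,I)\,P_\tau^{(K_1)}\Big)\oplus I_k.
\]
Now apply Lemma \ref{lem:wreath}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
We first choose the parameters. Put $\kappa=6m^3+5m^2+1$, $\delta=\e/(14\kappa)$ and $q=\lfloor1/\delta\rfloor$. Choose distinct odd primes $\ell_1,\ldots,\ell_q$ different from $m$, and let $N=2m\ell_1\cdots\ell_q$. Let $C_i\in\SL_{\ell_i-1}(\Z)$ be the companion matrix of the cyclotomic polynomial $\Phi_{2\ell_i}$. It represents multiplication by a root of unity $\zeta$ on $\Z[\zeta]$, so the automorphism $\zeta\mapsto\zeta^{-1}$ conjugates it to its inverse.

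The polynomials $x^m-1,\Phi_{2\ell_1},\ldots,\Phi_{2\ell_q}$ are pairwise comaximal in $\Z[x]$. Indeed, if $\Phi_a$ and $\Phi_{a'}$ lie in a common maximal ideal, they have a common root in a field of characteristic $p>0$. The order of this root is the prime-to-$p$ part of both $a$ and $a'$, so $a/a'$ is a power of $p$. None of the ratios $2\ell_i$, $2\ell_i/m$ and $\ell_i/\ell_{i'}$ (for $i\neq i'$) is a power of a prime.

Let $M$ be given. If $n$ is large, there is a multiple $b\geq c$ of $M\prod_i(\ell_i-1)$ with $\delta n\leq b\leq2\delta n$. Let $K_0,K_1,K$ be as in Lemma \ref{lem:end}, and put $t=mK+b=\kappa b$. Then $7t\leq\e n$. Let $j\geq2$ be the least integer such that
\[
r:=n-t-2mK-(j-2)b\leq4b,
\]
and note that $r>0$. Put $b_1=t$, $b_2=mK$ and $b_3=\cdots=b_j=b$. Each $b_i$ is a multiple of $b$, and their sum is less than $n$. Hence $j\leq n/b\leq1/\delta$, so $j\leq q$. Define
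\[
E_i=C_i^{\oplus b_i/(\ell_i-1)},\qquad k=mK_0+r,\qquad D=E_1\oplus\cdots\oplus E_j\oplus P^{\oplus K_1}\oplus I_k.
\]
This is an element of $\SL_n(\Z)$. The multiplicities of the blocks $C_i$ and $P$ are divisible by $M$, so, after reordering the blocks, $D$ has the required form.

(1) Every block of $D$ is conjugate to its inverse. Apart from $I_k$, the blocks are companion matrices of sizes $a\geq2$. Such a block displaces the frame $(e_1,e_3,\ldots)$ of size $\lfloor a/2\rfloor\geq a/3$. Since $k\leq K_1\leq n/m\leq n/5$, the matrix $D$ displaces a frame of size at least $4n/15\geq n/4$.

(2) The matrix $g_0=g$ displaces a $(6t+1)$-frame. By Lemma \ref{lem:moves}(2), it has a reduction $g_1$ of step $b_1$ that displaces an $(mK+b)$-frame twice. Apply Lemma \ref{lem:moves}(3) with $J=P_\tau^{(K)}$. We get a reduction $g_2$ of $g_1$, of step $b_2$, with an invariant direct summand on which it acts as $P_\tau^{(K)}$. The quotient by this summand has rank $n-t-2mK$, and the induced map on it displaces a $b$-frame.

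As long as the rank of the quotient exceeds $4b$, we apply Lemma \ref{lem:moves}(1) in the quotient and lift the reduction by Lemma \ref{lem:carry}. This gives successive reductions $g_3,\ldots,g_j$ of step $b$. The last one has determinant 1 and acts as $P_\tau^{(K)}$ on an invariant direct summand of corank $r\leq4b$. By Lemma \ref{lem:end}, $g_j$ is a product of two conjugates of $P^{\oplus K_1}\oplus I_k$.

Finally, for $i=j,j-1,\ldots,1$, apply Lemma \ref{lem:lift} to the reduction $g_i$ of $g_{i-1}$, with
\[
E=E_i,\qquad f=\Phi_{2\ell_i},\qquad f'=(x^m-1)\prod_{i<i'\leq j}\Phi_{2\ell_{i'}}.
\]
It shows that $g_{i-1}$ is a product of two conjugates of $E_i\oplus\cdots\oplus E_j\oplus P^{\oplus K_1}\oplus I_k$. The case $i=1$ is the assertion.
\end{proof}

\section{Proof of Theorem \ref{thm:class}}\label{sec:class}

We need two more lemmas. The first produces word values from finite $p$-groups. A similar idea is used in \cite[\S3]{LST2} for covers of alternating groups.

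\begin{lemma}\label{lem:values}
Let $w$ be a non-trivial word and let $N$ be square-free. There is $M=M(w,N)$ such that $T^{\oplus M}\in w(\SL_{aM}(\Z))$ for every $a$ and every $T\in\GL_a(\Z)$ with $T^N=I$.
\end{lemma}

\begin{proof}
Let $p$ be a prime. Free groups are residually finite $p$-groups, so we can choose a finite $p$-group quotient $Q_p$ of $F_d$, of minimal order, in which the image $z_p$ of $w$ is non-trivial. By minimality, $z_p$ lies in every central subgroup of order $p$. So $z_p$ is central and has order $p$. Thus $z=(z_p)_p$ is a central element of order $N$ in $Q=\prod_{p\mid N}Q_p$, and $z\in w(Q)$.

Let $z$ act on $\Z^a$ by $T$, and let $\Lambda=\Z[Q]\otimes_{\Z[\langle z\rangle]}\Z^a$. As $z$ is central, it acts on $\Lambda$ as $T^{\oplus|Q|/N}$. Every element of $Q$ acts on $\Lambda\oplus\Lambda$ with determinant 1, so we can take $M=2|Q|/N$.
\end{proof}

\begin{lemma}\label{lem:supp}
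Let $R$ be a Dedekind domain and let $g\in\SL_n(R)$. If $\supp(g)\geq8(s+1)$, then $g$ displaces an $s$-frame.
\end{lemma}

\begin{proof}
Put $t=s+1$. First let $h$ be an endomorphism of a vector space such that $\rank(h-\lambda)\geq4t$ for all scalars $\lambda$. We claim that $h$ displaces a $t$-frame. Let $v$ be a displaced frame of maximal size $i$, let $W$ be the span of $(v,hv)$, and let $V_0$ be a complement of $W$. By maximality, every $x\in V_0$ satisfies $hx\in W+\langle x\rangle$. Hence $(h-\lambda)V_0\subseteq W$ for a single scalar $\lambda$. Then $\rank(h-\lambda)\leq4i$, so $i\geq t$. This proves the claim. It follows that some conjugate of $h$, by a matrix of determinant 1, has an invertible block in rows $t+1,\ldots,2t$ and columns $1,\ldots,t$.

By the Chinese remainder theorem, $\SL_a(R)$ maps onto $\prod_{\fp\in S}\SL_a(R/\fp)$ for every $a$ and every finite set $S$ of maximal ideals. Apply the claim modulo one maximal ideal. After conjugating $g$, we may assume that its block $B_1$ in the above position has non-zero determinant. Let $S$ be the finite set of maximal ideals containing $\det B_1$.

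Let $h$ be the lower right block of $g$ of size $n-2t$. Deleting $2t$ rows and $2t$ columns lowers the rank by at most $4t$, so the claim applies to $h$ modulo each $\fp\in S$. Conjugating $g$ by an element of $I_{2t}\oplus\SL_{n-2t}(R)$ does not change $B_1$. So we may also assume that the block in rows $3t+1,\ldots,4t$ and columns $2t+1,\ldots,3t$ is invertible modulo each $\fp\in S$.

Let $B$ be the $2t\times2t$ submatrix of $g$ formed by the rows and columns of these two blocks. It has rank at least $t$ modulo every maximal ideal. By the invariant factor theorem for Dedekind domains, the image of $B$ contains a direct summand of $R^{2t}$ of rank $t$. Hence it contains an $s$-frame $Bv$. Then $v$ is a frame, which we regard as a frame in $R^n$ supported on the column indices of $B$. The row indices of $B$ are disjoint from its column indices. Composing the projection to the row indices with a left inverse of $Bv$, we get $\varphi$ with $\varphi v=0$ and $\varphi gv=I$. By Lemma \ref{lem:frames}(1), $g$ displaces $v$.
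\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Apply Theorem \ref{thm:step} with $\e'=\min(\e/9,1/5)$ in place of $\e$, and with $M=\prod_{w\in\cW}M(w,N)$. Since $k\geq1$, the centralizer of $D$ in $\GL_n(R)$ contains matrices of every unit determinant. So $\cC$ is also the conjugacy class of $D$ in $\GL_n(R)$.

Assertion (1) follows from Theorem \ref{thm:step}(1) and Lemma \ref{lem:values}, because a direct sum of values of $w$ and an identity matrix is a value of $w$. If $n$ is large and $\supp(g)\geq\e n$, then Lemma \ref{lem:supp} shows that $g$ displaces a frame of size at least $\e'n$. This gives (2).

To prove (3), let $g\in\SL_n(R)$, let $s=\lfloor n/4\rfloor$, and let $v$ be any $s$-frame. By Lemma \ref{lem:frames}(3), there is a surjection $\varphi\colon R^n\to R^s$ that kills $v$ and $g^{-1}v$. Choose $u$ with $\varphi u=I$. Then $(v,u)$ and $(g^{-1}v,u)$ are frames, and hence so is $(v,gu)$. The matrix $D$ displaces an $s$-frame, and $\GL_n(R)$ is transitive on $2s$-frames. So there is $X\in\cC$ with $Xv=u$. Then $gX$ displaces $v$. For large $n$ we have $s\geq n/5\geq\e'n$, so $gX\in\cC^2$ by Theorem \ref{thm:step}(2). Therefore $g\in\cC^2\cC^{-1}=\cC^3$.
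\end{proof}

\section{Proof of Theorems \ref{thm:three} and \ref{thm:two}, and optimality}\label{sec:words}

The only arithmetic input is bounded generation. For $\Z$, it is due to Carter and Keller \cite{CK}. The following uniform version combines the work of several authors; see \cite[Theorem A]{KPV} and the references there.

\begin{theorem}\label{thm:bg}
There is a constant $L$ such that, for every arithmetic ring $R$, every element of $\SL_3(R)$ is a product of at most $L$ elementary matrices.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:three} and \ref{thm:two} and of Corollary \ref{cor:comm}]
Elementary matrices are commutators in $\SL_3(R)$. By Theorem \ref{thm:bg}, all arithmetic rings have property $P(c)$ for one and the same $c$. The two theorems now follow from Theorem \ref{thm:class}, with $\cW$ the set of the given words.

For the corollary, take $\cW=\{[x,y]\}$. Every element of $\cC$ is a commutator, and so is every element of $\cC^2=\cC\cC^{-1}$. Hence every element of $\SL_n(R)=\cC^2\cC$ is a product of two commutators.
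\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Given $d\geq1$, choose a prime $p\equiv3\pmod8$ that does not divide $d$. There is an element of $\SL_n(\Z)$ congruent to $I$ modulo $d$ and to $-I$ modulo $p$. So it suffices to show that $x^8=-y^8$ has no solution in $\GL_n(\F_p)$.

For $z\in\GL_n(\F_p)$, let $\mu_j(z)$ be the number of eigenvalues of $z$, counted with multiplicity, whose multiplicative order has 2-part $2^j$. The order of $p$ modulo 16 is 4. So, for $j\geq4$, these eigenvalues form Frobenius orbits of lengths divisible by 4, and $4\mid\mu_j(z)$. Hence $\mu_j(z^8)=\mu_{j+3}(z)$ is divisible by 4 for all $j\geq1$. If $x^8=-y^8$, then $\mu_0(x^8)=\mu_1(y^8)$, and
\[
n=\mu_1(y^8)+\sum_{j\geq1}\mu_j(x^8)\equiv0\pmod4,
\]
a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:fix.n}}\label{sec:fix.n}

We follow the outline of \cite{AM,Gv}, and use three known results.
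\begin{itemize}
\item[(a)] \cite[Theorem 1.4]{AM} There is $C_0$ such that, for every non-trivial word $w$, there is $d\geq1$ with the following property: for all $n\geq3$, every element of $\SL_n(\Z)$ congruent to $I$ modulo $d$ is a product of at most $C_0$ values of $w^{\pm1}$.
\item[(b)] \cite[Theorem 12]{Pr} If $A$ is a commutative ring, $n\geq3$, $g\in\GL_n(A)$, $i\neq j$ and $k\neq l$, then $e_{k,l}(g_{i,j})$ is a product of eight conjugates of $g^{\pm1}$.
\item[(c)] \cite[Theorem 1]{Lub} If $G$ is a finite non-abelian simple group, then every automorphism-invariant subset of $G$ containing 1 has the form $w(G)$ for some word $w$.
\end{itemize}

\begin{lemma}\label{lem:local}
Let $n\geq3$, let $A=\Z/p^k\Z$ with $p$ prime, and let $Y\subseteq\SL_n(A)$ be a symmetric set that contains $I$ and is invariant under conjugation by $\GL_n(A)$. Then $\langle Y\rangle=Y^{82n}$.
\end{lemma}

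\begin{proof}
Let $\mathfrak a$ be the ideal generated by the off-diagonal entries of the elements of $Y$. Conjugating by the matrices $e_{i,j}(1)$, we see that $\mathfrak a$ contains all differences of diagonal entries. So $Y$ consists of scalars modulo $\mathfrak a$. The ideals of $A$ form a chain, so $\mathfrak a$ is generated by a single entry $g_{i,j}$ with $g\in Y$ and $i\neq j$. By (b), $e_{1,2}(g_{i,j}a)=[e_{1,3}(g_{i,j}),e_{3,2}(a)]\in Y^{16}$ for all $a\in A$. Thus $Y^{16}$ contains the set $Z$ of all $\GL_n(A)$-conjugates of the matrices $e_{1,2}(a)$ with $a\in\mathfrak a$.

The set $Z$ contains every matrix that differs from $I$ only by off-diagonal entries from $\mathfrak a$ in a single row or a single column. It also contains
\[
t(a)=e_{1,2}(1)e_{2,1}(a)e_{1,2}(-1)=\begin{pmatrix}1+a&-a\\a&1-a\end{pmatrix}\oplus I_{n-2}\qquad(a\in\mathfrak a).
\]
Let $h\in\SL_n(A)$ be congruent to $I$ modulo $\mathfrak a$. Five multiplications by elements of $Z$ bring $h$ to the form $1\oplus h'$. Namely, make the $(1,1)$-entry a unit $u$ (this is needed only if $\mathfrak a=A$), clear the first column, multiply on the left by $t(u^{-1}-1)$, and clear the first column and the first row. By induction, $h\in Z^{5(n-1)}\subseteq Y^{80n}$.

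Finally, the image of $\langle Y\rangle$ modulo $\mathfrak a$ is a group of $n$th roots of unity in $A/\mathfrak a$, so its order is at most $2n$. Hence $\langle Y\rangle=Y^{80n+2n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fix.n}]
Let $w\neq1$, let $d$ be as in (a), and let $g\in\langle w(\SL_n(\Z))\rangle$. By Lemma \ref{lem:local}, modulo each prime power dividing $d$, the element $g$ is a product of $82n$ values of $w^{\pm1}$. Inserting identity factors, we can write it as a product of $164n$ factors that are alternately values of $w$ and of $w^{-1}$. By the Chinese remainder theorem, the same holds modulo $d$. Since $\SL_n(\Z)$ maps onto $\SL_n(\Z/d\Z)$, the upper bound follows from (a).

For the lower bound, (c) gives a word whose values in $\SL_n(\F_2)$ are the identity and the transvections. Its verbal subgroup in $\SL_n(\Z)$ maps onto $\SL_n(\F_2)$. An element of $\SL_n(\F_2)$ without non-zero fixed vectors is not a product of fewer than $n$ transvections, so the width of this word is at least $n$.
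\end{proof}

\end{document}
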